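\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz-cd}
\usepackage[hypertexnames=false]{hyperref}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator*{\hocolim}{hocolim}

\theoremstyle{plain}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
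\numberwithin{equation}{section}

\title{Flat tangent bundles up to homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A closed manifold of dimension $n\geq 5$ receives a tangential acyclic map from a
manifold with flat tangent bundle if and only if its rational Pontryagin classes
vanish. In particular there are homology spheres with flat tangent bundle in all
these dimensions, including the even ones. The proof compares the plus-construction
of the discrete group $\SL_n(\bR)$ with $B\SO(n)$ one degree beyond the stable range.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Tangentially flat manifolds}
Let $M$ be a closed connected smooth $n$-manifold. A real vector bundle is
\emph{flat} if it is associated to a representation of the fundamental group, and
$M$ is \emph{tangentially flat} if $TM$ is flat. The problem of deciding which
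manifolds are tangentially flat goes back to Milnor \cite{Milnor58}. Chern--Weil
theory gives a necessary condition, that the rational Pontryagin classes vanish, but
it says nothing about the Euler class. Our main result is that up to homology there
is no other condition. A map is called \emph{acyclic} if it induces an isomorphism on
homology for every local coefficient system on its target.

\begin{MainThm}\label{thm:A}
For $n\geq 5$ the following are equivalent.
\begin{enumerate}[(i)]
\item The Pontryagin classes $p_i(M)\in H^{4i}(M;\bQ)$ vanish for all $i>0$.
\item There are a closed tangentially flat $n$-manifold $M'$ and an acyclic map
$f\colon M'\to M$ with $TM'\cong f^*TM$.
\end{enumerate}
When these hold $M'$ can be chosen cobordant to $M$. If $M$ is stably parallelisable
then the holonomy can be chosen to lie in $\SL_n(\bQ)$.
\end{MainThm}

In dimension two the Euler class is an obstruction: Milnor \cite{Milnor58} proved
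that a tangentially flat surface has $\chi=0$. The same was once expected in all
dimensions, and Hirsch--Thurston \cite{HirschThurston} proved it when the fundamental
group is a free product of virtually solvable groups. Smillie \cite{Smillie} then
found counterexamples in each even dimension $n\geq4$, the first being
$(\Sigma_3\times\Sigma_3)\,\#\,6(S^1\times S^3)$. His manifolds are stably
parallelisable, and their tangent bundles are sums of flat plane bundles, so that
their Euler classes are products of classes of degree two. This leaves the question
of what a flat connection on $TM$ does imply about the homology and the
characteristic classes of $M$, and Theorem~\ref{thm:A} answers it for $n\geq5$.

Taking $M=S^{2m}$ gives a tangentially flat integral homology sphere, with $\chi=2$.
We know of no earlier example of an even-dimensional tangentially flat homology
sphere, even with rational coefficients. Taking $M=\RP^{2m}$ gives a tangentially flat
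manifold with $\chi=1$. These and other consequences are in
Section~\ref{sec:consequences}.

The theorem fails for $n=2$, and we do not know whether it holds for $n=4$. The
connections it produces are not claimed to be torsion-free, and the manifolds are not
claimed to be aspherical. It therefore decides neither Chern's conjecture that closed
affine manifolds have $\chi=0$, for which see Klingler \cite{Klingler}, nor the
corresponding conjecture for aspherical tangentially flat manifolds, for which see
Bucher--Gelander \cite{BucherGelander}.

There is a parallel statement for arbitrary bundles.

\begin{MainThm}\label{thm:B}
Let $\xi$ be a real vector bundle of rank $n\geq3$ over a finite connected complex $X$
of dimension at most $n$. The rational Pontryagin classes of $\xi$ vanish if and only
if there are a finite complex $K$ and an acyclic map $q\colon K\to X$ such that
$q^*\xi$ is flat.
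\end{MainThm}

\subsection{The unstable plus-construction}
Both theorems come from a lifting property of a plus-construction. We use the
following facts from \cite{HausmannHusemoller}. A map $X\to Y$ of connected spaces is
acyclic if and only if it is an isomorphism on homology with coefficients in
$\bZ[\pi_1Y]$, and if and only if its homotopy fibre has the integral homology of a
point. Acyclic maps are preserved by homotopy pullback and homotopy pushout. They have
a \emph{universal property}: a map $X\to Z$ which kills $\ker(\pi_1X\to\pi_1Y)$ factors
over $Y$, uniquely up to homotopy.

\begin{definition}
Let $F\subset\bR$ be a subfield, and let $G_n$ be the discrete group of matrices in
$\GL_n(F)$ of determinant $\pm1$. Choose a plus-construction
$B\SL_2(F)\subset B\SL_2(F)^+$ of the perfect discrete group $\SL_2(F)$, and put
\[
B_n=BG_n\cup_{B\SL_2(F)}B\SL_2(F)^+,\qquad B_\infty=\bigcup_nB_n .
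\]
\end{definition}

The inclusion $\iota\colon BG_n\to B_n$ is acyclic. As $\SL_2(F)$ normally generates
$\SL_n(F)$ we have $\pi_1B_n=\{\pm1\}$, and the universal cover $\widetilde B_n$ is a
model for $B\SL_n(F)^+$. As our model for $B\OO(n)$ we take the classifying space of the
Lie group $\GL_n(\bR)$. One choice of extension of $B\SL_2(F)\to B\OO(2)$ over the
plus-construction then gives strictly commutative squares
\begin{equation}\label{eq:square}
\begin{tikzcd}
B_n \rar{c_n}\dar & B\OO(n)\dar\\
B_\infty \rar{c_\infty} & B\OO,
\end{tikzcd}
\end{equation}
in which $c_n\circ\iota$ classifies the universal flat bundle.

\begin{MainThm}\label{thm:C}\mbox{}
\begin{enumerate}[(i)]
\item For any $F$ and any $n\geq3$, the map from $B_n$ to the homotopy pullback
$B_\infty\times^h_{B\OO}B\OO(n)$ induced by \eqref{eq:square} is $n$-connected.
\item For $F=\bR$, any map from a finite complex to $B\OO$ whose rational Pontryagin
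classes vanish lifts to $B_\infty$ up to homotopy.
\end{enumerate}
\end{MainThm}

Part (ii) is a formal consequence of a theorem of Suslin \cite{Suslin}, and it only
concerns stable bundles. Part (i) is what gives access to the tangent bundle itself.
The homological stability theorem of Hutchinson--Tao \cite{HutchinsonTao} shows that
the map is $(n-1)$-connected, and we gain the last degree, which is where the Euler
class lives, from an explicit relative cycle.

To return from $B_n$ to finite complexes and manifolds we use the following.

\begin{MainThm}\label{thm:D}
Let $X$ be a finite connected complex and $g\colon X\to B_r$ a map, with $r\geq3$.
\begin{enumerate}[(i)]
\item There are a finite complex $K$, an acyclic map $q\colon K\to X$, and a map
$h\colon K\to BG_r$ such that $\iota\circ h\simeq g\circ q$.
\item If $X$ is a closed smooth manifold of dimension $n\geq5$, then $K$ can be taken
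to be a closed smooth $n$-manifold cobordant to $X$, with $TK\cong q^*TX$.
\end{enumerate}
\end{MainThm}

\begin{remark}
Lifting maps along a plus-construction by changing a manifold within its homology type
is due to Hausmann \cite{Hausmann} and Hausmann--Vogel \cite{HausmannVogel}, and
Theorem~\ref{thm:D} is in substance theirs. We prove it in Section~\ref{sec:D} because
$G_r$ is not finitely generated and because we need to keep track of the unstable
tangent bundle.
\end{remark}

\subsection{Proof of Theorems \ref{thm:A} and \ref{thm:B}, assuming Theorems
\ref{thm:C} and \ref{thm:D}}\label{sec:deduction}
The rational Pontryagin classes of a flat bundle vanish, and an acyclic map is
injective on cohomology. So in both theorems the condition on Pontryagin classes is
necessary.

Conversely, let $\xi\colon X\to B\OO(n)$ have vanishing rational Pontryagin classes, with
$\dim X\leq n$, and take $F=\bR$. By Theorem~\ref{thm:C}(ii) the stabilisation of $\xi$
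lifts to $B_\infty$, so $\xi$ lifts to the homotopy pullback
$B_\infty\times^h_{B\OO}B\OO(n)$. By Theorem~\ref{thm:C}(i) and the bound on $\dim X$ it
lifts further, to a map $g\colon X\to B_n$ with $c_n\circ g\simeq\xi$. With $K$, $q$ and
$h$ as in Theorem~\ref{thm:D}(i), the bundle $q^*\xi$ is classified by
$c_n\circ\iota\circ h$ and so is flat. This proves Theorem~\ref{thm:B}. Taking $X=M$ and
$\xi=TM$, and using Theorem~\ref{thm:D}(ii), proves the equivalence and the cobordism
statement in Theorem~\ref{thm:A}.

If $\xi$ is stably trivial then its stabilisation lifts to $B_\infty$ for every $F$, by
the constant map, so the same argument applies with $F=\bQ$. The holonomy then has
determinant $1$ because $\xi$ is orientable. \qed

\section{Proof of Theorem \ref{thm:C}: The relative Euler class}\label{sec:C}

We quote two results on the homology of discrete groups. Write
$\SL(F)=\bigcup_n\SL_n(F)$.

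\begin{theorem}[Hutchinson--Tao \cite{HutchinsonTao}]\label{thm:HT}
If $F$ is a field of characteristic zero, then
$H_j(\SL_n(F);\bZ)\to H_j(\SL_{n+1}(F);\bZ)$ is an isomorphism for $j<n$ and is
surjective for $j=n$.
\end{theorem}

\begin{theorem}[Suslin {\cite[Section 4]{Suslin}}]\label{thm:Suslin}
The map $B\SL(\bR)\to B\SO$ from the classifying space of the discrete group
$\SL(\bR)$ is an isomorphism on $\bF_p$-homology for every prime $p$.
\end{theorem}

Theorem~\ref{thm:HT} says that the first relative homology group of
$(\SL_{n+1}(F),\SL_n(F))$ which can be non-zero is in degree $n+1$. Schlichting
\cite{Schlichting} has identified it with a Milnor--Witt $K$-group. We need just one
element of it, which is built from the following rational form of Milnor's examples.

\begin{lemma}\label{lem:surface}
There is a closed oriented surface $\Sigma$ and a homomorphism
$\pi_1\Sigma\to\SL_2(\bQ)$ whose associated plane bundle has Euler number $1$.
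\end{lemma}

\begin{proof}
Let $\widetilde G$ be the universal cover of the Lie group $\SL_2(\bR)$, and let
$x(t)$ and $y(t)$ be the one-parameter subgroups of $\widetilde G$ lying over
$\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$. If $a$ lifts
$\diag(2,\tfrac12)$ then $ax(t)a^{-1}=x(4t)$ and $a^{-1}y(t)a=y(4t)$, so
\[
x(3t)=[a,x(t)],\qquad y(3t)=[a^{-1},y(t)].
\]
The element $w=x(1)y(-1)x(1)$ lies over the rotation through $-\pi/2$. The path
$x(t)y(-t)x(t)$, $0\le t\le1$, moves the first basis vector along $(1-t^2,-t)$, which
turns through exactly $-\pi/2$. Hence $w^4$ generates the kernel of
$\widetilde G\to\SL_2(\bR)$. We have written $w^4$ as a product of twelve commutators
of lifts of rational matrices. These matrices define a representation of the
fundamental group of the surface of genus twelve, and by Milnor's formula
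\cite{Milnor58} its Euler number is $\pm1$. Orient the surface so that it is $1$.
\end{proof}

The pair $(B\SO(n+1),B\SO(n))$ is equivalent to the disc and sphere bundle of the
universal oriented bundle of rank $n+1$. Evaluating the Thom class therefore gives
an isomorphism $H_{n+1}(B\SO(n+1),B\SO(n);\bZ)\cong\bZ$. The Thom class restricts to the
Euler class on $B\SO(n+1)$, and the boundary of a generator is the class of the fibre
$S^n\to B\SO(n)$, which classifies $TS^n$.

\begin{lemma}\label{lem:onto}
For $n\geq2$ the homomorphism
\[
H_{n+1}(\SL_{n+1}(F),\SL_n(F);\bZ)\lra H_{n+1}(B\SO(n+1),B\SO(n);\bZ)\cong\bZ
\]
is surjective.
\end{lemma}

\begin{proof}
The product of $m$ copies of the representation in Lemma~\ref{lem:surface} is a
homomorphism $\rho\colon\pi_1(\Sigma^m)\to\SL_{2m}(\bQ)\subset\SL_{2m}(F)$ with Euler
number $1$. If $n+1=2m$ then the image of $\rho_*[\Sigma^m]$ in relative homology maps to
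a generator.

Suppose that $n=2m$. Let $s=\diag(-1,1,\ldots,1)\in\GL_n(\bQ)$ and
$\bar\rho=s\rho s^{-1}$. The bundle associated to $\bar\rho$ is that of $\rho$ with the
opposite orientation, so the Euler class takes the value $2$ on
\[
z=\rho_*[\Sigma^m]-\bar\rho_*[\Sigma^m]\in H_n(\SL_n(F);\bZ).
\]
In $\SL_{n+1}(F)$ the two representations are conjugate by $\diag(s,-1)$, so $z$ maps to
zero there, and $z=\partial z'$ for a relative class $z'$. Suppose that $z'$ maps to $k$
times the generator. Then $z$ maps to $k$ times the class of $S^n\to B\SO(n)$, on which
the Euler class takes the value $\pm\chi(S^n)=\pm2$. Thus $k=\pm1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}(i)]
The map in question lies over $B_\infty$, so it is enough to show that the map
\[
\phi\colon \mathrm{hofib}(B_n\to B_\infty)\lra\OO/\OO(n)
\]
between the vertical homotopy fibres of \eqref{eq:square} is $n$-connected.

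The inclusion $B_n\to B_\infty$ is an isomorphism on $\pi_1$, and on universal covers
\[
H_j(\widetilde B_\infty,\widetilde B_n;\bZ)\cong H_j(\SL(F),\SL_n(F);\bZ),
\]
which vanishes for $j\leq n$ by Theorem~\ref{thm:HT}. So the pair $(B_\infty,B_n)$ is
$n$-connected, as is $(B\OO,B\OO(n))$. The source and target of $\phi$ are therefore
$(n-1)$-connected, and the relative Hurewicz theorem identifies $\pi_n(\phi)$ with
\[
H_{n+1}(\SL(F),\SL_n(F);\bZ)\lra H_{n+1}(B\SO,B\SO(n);\bZ).
\]
The target is a quotient of $H_{n+1}(B\SO(n+1),B\SO(n);\bZ)$, because
$(B\SO,B\SO(n+1))$ is $(n+1)$-connected. By Lemma~\ref{lem:onto} the map $\pi_n(\phi)$ is
surjective, so $\phi$ is $n$-connected.
\end{proof}

For the second part we use a standard property of rationalisation.

\begin{lemma}\label{lem:rational}
Let $Y\to Z$ be a map of simply-connected spaces which is an isomorphism on
$\bF_p$-homology for all $p$. A map $X\to Z$ lifts to $Y$ up to homotopy as soon as
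the composite $X\to Z_\bQ$ lifts to $Y_\bQ$.
\end{lemma}

\begin{proof}
The homotopy fibre $\Phi$ of $Y\to Z$ is connected and nilpotent, and by the Serre
spectral sequence it is $\bF_p$-acyclic for all $p$. Its reduced integral homology
groups are therefore $\bQ$-vector spaces, so $\Phi\simeq\Phi_\bQ$. As $\Phi_\bQ$ is the
homotopy fibre of $Y_\bQ\to Z_\bQ$, it follows that $Y\simeq Z\times^h_{Z_\bQ}Y_\bQ$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}(ii)]
Let $\xi$ be a stable bundle over a finite complex $X$ with vanishing rational
Pontryagin classes. If $\xi$ is orientable then the composite
$X\to B\SO_\bQ\simeq\prod_{i>0}K(\bQ,4i)$ is null, so $\xi$ lifts to
$\widetilde B_\infty$ by Theorem~\ref{thm:Suslin} and Lemma~\ref{lem:rational}.

In general let $L$ be the determinant line bundle of $\xi$. The orientable case gives a
lift of $\xi\oplus L$ to $\widetilde B_\infty$. The bundle $L$ is pulled back from some
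$\RP^N$, and $\widetilde{KO}(\RP^N)$ is finite, so $L^{\oplus(k+1)}$ is stably trivial for
some $k\geq0$. The homomorphism
\[
\{\pm1\}\times\SL(\bR)\lra \textstyle\bigcup_nG_n,\qquad
(\varepsilon,A)\longmapsto\diag(\varepsilon I_k,A)
\]
gives a map $\RP^\infty\times B\SL(\bR)\to B_\infty$, which by the universal property
extends over $\RP^\infty\times\widetilde B_\infty$. By uniqueness in the universal
property, the composite of this extension with $c_\infty$ classifies
$(L',\eta)\mapsto (L')^{\oplus k}\oplus\eta$. Evaluating it on $(L,\xi\oplus L)$ gives a
lift of $\xi\oplus L^{\oplus(k+1)}$, which is stably isomorphic to $\xi$.
\end{proof}

\section{Proof of Theorem \ref{thm:D}: Homology surgery}\label{sec:D}

The homotopy pullback of $\iota$ along $g$ already maps acyclically to $X$. We make it
finite in two steps, then replace it by a manifold, and finally identify the tangent
bundle of that manifold. In this section $Y^+$ denotes a functorial model of the
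plus-construction with respect to the maximal perfect subgroup of $\pi_1Y$.

Give $BG_r$ the cell structure of the bar construction. Call a finite subcomplex
$Y\subset BG_r$ \emph{good} if $\det\colon\pi_1Y\to\{\pm1\}$ is surjective with perfect
kernel. In that case $\pi_1(Y^+)=\{\pm1\}$.

\begin{lemma}\label{lem:good}
There is a good $Y$ such that $g$ factors up to homotopy through $Y^+\to B_r$.
\end{lemma}

\begin{proof}
We first show that every finite subcomplex $Y_0$ lies in a good one. Each 1-cell of
$Y_0$ is an element of $G_r$, and so is a product of elementary matrices and of
$s=\diag(-1,1,\ldots,1)$. Let $\Lambda\subset F$ be the subring generated by the entries
of these finitely many elementary matrices. Since $r\geq3$, the relation
$[e_{ij}(a),e_{jk}(b)]=e_{ik}(ab)$ shows that the group $E_r(\Lambda)$ generated by the
elementary matrices over $\Lambda$ is finitely generated and perfect. It is normalised
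by $s$, and $Y_0\subset BH$ for $H=E_r(\Lambda)\rtimes\langle s\rangle$.

Add finitely many 1-cells to obtain $Y_1\subset BH$ with $\pi_1Y_1\to H$ surjective.
The kernel $N$ of $\det\colon\pi_1Y_1\to\{\pm1\}$ is finitely generated and surjects onto
the perfect group $E_r(\Lambda)$. Each of its generators is therefore congruent modulo
$[N,N]$ to an element of $\ker(\pi_1Y_1\to H)$. Such an element is a word in the 1-cells
of $Y_1$, and it is killed by adding the 2-cells of $BH$ which record the inverses of
its letters and its successive partial products. All the new 1-cells are then
expressed in terms of old ones. The resulting finite complex $Y$ has $\pi_1Y$ a
quotient of $\pi_1Y_1$ in which the image of $N$ is perfect, so $Y$ is good.

The good subcomplexes thus form a directed set with union $BG_r$. Homology and
fundamental groups commute with directed homotopy colimits, so
\[
BG_r\simeq\hocolim_YY\lra\hocolim_YY^+
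\]
is acyclic, with kernel $\SL_r(F)$ on $\pi_1$. By the universal property it is
equivalent to $\iota$. As $X$ is finite, $g$ factors through some $Y^+$.
\end{proof}

The next lemma contains Theorem~\ref{thm:D}(i). Write $\pi=\pi_1X$.

\begin{lemma}\label{lem:finite}
There are a finite complex $K$, an acyclic map $q\colon K\to X$, and a map
$h\colon K\to BG_r$ with $\iota\circ h\simeq g\circ q$. They can be chosen so that the
kernel of $\pi_1K\to\pi$ is finitely generated and the $\bZ[\pi]$-chain equivalence
induced by $q$ is simple.
\end{lemma}

\begin{proof}
Let $Y$ be as in Lemma~\ref{lem:good}, let $A$ be the homotopy fibre of $Y\to Y^+$, and
let $E=X\times^h_{Y^+}Y$. Then $E\to X$ is acyclic with homotopy fibre $A$, and its
composite with $g$ lifts to $BG_r$.

Say that a space has \emph{finite type} if it is equivalent to a complex with finite
skeleta. The universal cover of $Y^+$ has the homology of a double cover of $Y$, so the
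homotopy groups of $Y^+$ are finitely generated. Hence $\Omega Y^+$ has two components,
each a simple space with finitely generated homotopy groups, and so it has finite type.
The total space of a fibration has finite type if its base and fibre do. Applying this
to $\Omega Y^+\to A\to Y$ and then to $A\to E\to X$ shows that $A$ and $E$ have finite type.
In particular $\ker(\pi_1E\to\pi)$, being a quotient of $\pi_1A$, is finitely generated.

Choose $d>\max(2,\dim X)$, and let $K_0$ be the $d$-skeleton of a model of $E$ with
finite skeleta. The algebraic mapping cone of $K_0\to X$ over $\bZ[\pi]$ is a finite based
free complex in degrees at most $d+1$. Its homology is $H_*(E,K_0;\bZ[\pi])$, which
vanishes in degrees at most $d$, so its homology in degree $d+1$ is finitely generated
and stably free. After wedging trivially mapped $d$-spheres onto $K_0$, this module is
free, and it has a basis for which the torsion of the mapping cone in
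$\mathrm{Wh}(\pi)$ is zero. By the relative Hurewicz theorem the map
\[
\pi_{d+1}(E,K_0)\cong H_{d+1}(E,K_0;\bZ[\pi_1E])\lra H_{d+1}(E,K_0;\bZ[\pi])
\]
is surjective. Attaching $(d+1)$-cells along lifts of the basis gives a finite complex
$K$ with a $\pi_1$-isomorphism $K\to E$, such that $K\to X$ is a simple
$\bZ[\pi]$-homology equivalence.
\end{proof}

From now on $X=M$ is a closed manifold of dimension $n\geq5$. Put $R=\bZ[\pi_1K]$, with
the involution determined by the orientation character of $M$, and let
$\varphi\colon R\to\bZ[\pi]$ be the surjection induced by $q$. By
Lemma~\ref{lem:finite}, $K$ is a simple Poincar\'e complex over $\bZ[\pi]$. We use the
following parts of the homology surgery of Cappell--Shaneson
\cite[Chapter I]{CappellShaneson}; see also \cite[Section 7.7]{Ranicki}.

\begin{enumerate}[(a)]
\item A degree one normal map $N\to K$ from a closed $n$-manifold has an obstruction
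$\sigma\in\Gamma^s_n(\varphi)$, which vanishes if and only if the map is normally
cobordant to a simple $\bZ[\pi]$-homology equivalence.
\item The natural map $j\colon\Gamma^s_n(\varphi)\to L^s_n(\bZ[\pi])$ sends $\sigma$ to
the Wall obstruction of $N\to M$. It is injective if $n$ is odd.
\item If $n=2k$, elements of $\Gamma^s_n(\varphi)$ are represented by
$(-1)^k$-quadratic forms $(V,\lambda,\mu)$ over $R$ which become simple and non-singular
over $\bZ[\pi]$, and $j$ is extension of scalars. Adding a hyperbolic form does not
change the class. A form represents zero if $\lambda$ and $\mu$ vanish on a submodule
whose image in $\bZ[\pi]\otimes_RV$ is a based Lagrangian (a subkernel in Wall's sense).
\end{enumerate}

The even-dimensional counterpart of (b) is due to Hausmann \cite{Hausmann}.

\begin{lemma}\label{lem:injective}
The map $j$ is also injective if $n$ is even.
\end{lemma}

\begin{proof}
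Our conventions are $\lambda(ax,by)=a\lambda(x,y)\bar b$ and
$\mu(x+y)=\mu(x)+\mu(y)+\lambda(x,y)$. Let $g_1,\ldots,g_d$ generate the perfect group
$P=\ker(\pi_1K\to\pi)$, and put $x_i=g_i-1$. As $P$ is normal, the $x_i$ generate
$I=\ker\varphi$ as a left ideal. As $P$ is perfect, its augmentation ideal equals its
own square, so
\[
x_i=\sum_lb_{il}x_l\qquad\text{for some }b_{il}\in I.
\]
Let $U$ be the hyperbolic form over $R$ with basis $u_1,\ldots,u_d,v_1,\ldots,v_d$ and
$\lambda(u_i,v_l)=\delta_{il}$. Put
\[
u_i'=u_i-\sum_lb_{il}u_l,\qquad v=\sum_l\bar x_lv_l .
\]
Then $\lambda(u_i,v)=x_i$, and so $\lambda(u'_i,v)=0$. Modulo $I$ we have $u_i'\equiv u_i$
and $v\equiv0$. Every $t\in I$ is equal to $\lambda(u_t,v)$ for some $u_t$ in the span of
the $u_i$.

Let $(V,\lambda,\mu)$ represent an element of $\ker j$. After adding a hyperbolic form,
there are $e_1,\ldots,e_c\in V$ whose images form a preferred basis of a Lagrangian.
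The \emph{errors} of this list are the elements $\lambda(e_a,e_b)$ for $a<b$, which lie
in $I$, and the elements $\mu(e_a)$, which have representatives in $I$. We remove one
error as follows. Replace $V$ by $V\oplus U$, append $u_1',\ldots,u_d'$ to the list, and
\begin{itemize}
\item if the error is $\lambda(e_a,e_b)=t$, replace $e_a$ by $e_a-u_t$ and $e_b$ by
$e_b+v$;
\item if the error is $\mu(e_a)=[t]$, replace $e_a$ by $e_a-u_t+v$.
\end{itemize}
The chosen error becomes zero and the other old errors are unchanged. The new
elements contribute none, since $\mu(u_i')=0$ and $u_i'$ is orthogonal to $V$, to all the
$u_l$, and to $v$. Modulo $I$ the new list differs from
$e_1,\ldots,e_c,u_1,\ldots,u_d$ by elementary operations, so its image is again a
preferred basis of a Lagrangian. After finitely many steps there are no errors, and
the form represents zero by (c).
\end{proof}

\begin{lemma}\label{lem:tangent}
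If a normal map $f\colon M'\to M$ of closed $n$-manifolds is acyclic and is normally
cobordant to the identity, then $TM'\cong f^*TM$.
\end{lemma}

\begin{proof}
Choose a connected normal cobordism $W$ from $M$ to $M'$. It has a retraction
$\bar f\colon W\to M$ extending $f$, and a stable isomorphism
$TW\cong\bar f^*TM\oplus\bR$ which along $M$ is the standard one given by the inward
normal.

We first arrange that $\chi(W,M)=0$. If $n$ is even this is automatic, as
$2\chi(W)=\chi(M)+\chi(M')=2\chi(M)$. If $n+1=2k$, consider the kernel $K_*$ of
$\bar f_*\colon H_*(W;\bF_2)\to H_*(M;\bF_2)$, which is isomorphic to
$H_*(W,M;\bF_2)$. It is the surgery kernel of a degree one map $W\to M\times[0,1]$ which
is a homology isomorphism on the boundary, so the intersection pairing on it is
non-singular. Thus $\chi(W,M)\equiv\dim K_k$ modulo $2$. The Wu class $v_k(W)$ is pulled
back along $\bar f$, so $x\cdot x=\langle v_k(W),x\rangle=0$ for $x\in K_k$. The pairing
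on $K_k$ is therefore alternating, and $\dim K_k$ is even. Connected sum with the stably
framed manifolds $S^1\times S^n$ and $S^2\times S^{n-1}$ changes $\chi(W,M)$ by $-2$ and
$+2$, so we can make it zero.

As $W$ is connected and $M'$ is non-empty, $W$ is obtained from $M$ up to homotopy by
attaching cells of dimension at most $n$. As $\OO/\OO(n+1)$ is $n$-connected, the stable
isomorphism can be deformed relative to $M$ into an unstable one. This gives a nowhere
zero vector field $\zeta$ on $W$, pointing inwards along $M$, with
$TW/\langle\zeta\rangle\cong\bar f^*TM$. The only obstruction to deforming $\zeta|_{M'}$
to the outward normal through nowhere zero sections lies in
$H^n(M';\bZ^{w_1})\cong\bZ$, and by the Poincar\'e--Hopf theorem it is
$\pm\chi(W,M)=0$. Hence $TM'\cong(TW/\langle\zeta\rangle)|_{M'}\cong f^*TM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}(ii)]
Let $K$, $q$ and $h$ be as in Lemma~\ref{lem:finite}, and let $\nu$ be the stable normal
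bundle of $M$. Since $q$ is acyclic, the map of Thom spectra $K^{q^*\nu}\to M^\nu$ is an
isomorphism on homology, and so is an equivalence. By the Pontryagin--Thom construction
there is a degree one normal map $N\to K$ whose composite with $q$ is normally
cobordant to the identity of $M$. Its obstruction $\sigma$ has $j(\sigma)=0$, so
$\sigma=0$ by (b) and Lemma~\ref{lem:injective}. By (a) it is normally cobordant to a
$\bZ[\pi]$-homology equivalence $M'\to K$.

The composite $f\colon M'\to K\to M$ is then acyclic and normally cobordant to the
identity, so $TM'\cong f^*TM$ by Lemma~\ref{lem:tangent}. The composite
$M'\to K\to BG_r$ is the required lift of $g\circ f$.
\end{proof}

\section{Consequences for homology types and cobordism}\label{sec:consequences}

We begin with a form of Theorem~\ref{thm:A} which does not refer to a tangential map.

\begin{corollary}\label{cor:types}
Let $X$ be a finite connected complex and $n\geq5$. There is an acyclic map to $X$ from
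a closed tangentially flat $n$-manifold if and only if $X$ is homotopy equivalent to a
closed smooth $n$-manifold whose rational Pontryagin classes vanish.
\end{corollary}

\begin{proof}
One direction is Theorem~\ref{thm:A}. For the other, let $M'\to X$ be acyclic with
$TM'$ flat. The kernel on $\pi_1$ is perfect, and it is normally generated by finitely
many elements because $\pi_1X$ is finitely presented. Kervaire's plus-construction for
manifolds \cite{Kervaire}, in the form given in \cite[Section 1.2]{GRW}, provides a
cobordism $C$ from $M'$ to a manifold $M$ such that $M'\to C$ is acyclic with the same
kernel and $M\to C$ is a homotopy equivalence. By the universal property
$M\simeq C\simeq X$. The rational Pontryagin classes of $C$ vanish because those of $M'$
do, and hence so do those of $M$.
\end{proof}

\begin{corollary}\label{cor:spheres}
For each $n\geq5$ there is a smooth integral homology $n$-sphere whose tangent bundle is
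flat, with holonomy in $\SL_n(\bQ)$. For even $n\geq6$, the integers which occur as Euler
numbers of flat oriented bundles of rank $n$ over homology $n$-spheres are exactly the
even ones.
\end{corollary}

\begin{proof}
The first statement is Theorem~\ref{thm:A} for $M=S^n$. For even $n$, the pullback of
$TS^n$ along a self-map of degree $k$ is stably trivial and has Euler number $2k$. As in
Section~\ref{sec:deduction} it lifts to $B_n$, and Theorem~\ref{thm:D}(ii) makes it flat
over a homology sphere.

Conversely, a degree one map from a homology sphere to $S^n$ is acyclic, so by the
universal property every bundle over a homology sphere is pulled back from $S^n$. By the
theorem of Bott--Milnor and Kervaire \cite{BottMilnor}, a bundle over $S^n$ with
$n\geq6$ has $w_n=0$ unless $n=8$. A bundle over $S^8$ with $p_2=0$ is stably trivial,
so it too has $w_n=0$. In each case the Euler number is even.
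\end{proof}

When $n$ is even the first statement cannot be improved in either of two natural
directions. The holonomy cannot lie in $\SL_n(\bZ)$, since by Sullivan \cite{Sullivan}
such a bundle has zero rational Euler class. The connection cannot be torsion-free,
since the holonomy of a perfect group preserves a volume form, and Klingler
\cite{Klingler} has shown that a closed affine manifold with a parallel volume form has
$\chi=0$.

\begin{corollary}\label{cor:cobordism}
Every unoriented cobordism class of dimension $n\geq5$ contains a connected
tangentially flat manifold.
\end{corollary}

\begin{proof}
The unoriented cobordism ring is generated by real projective spaces and Milnor
hypersurfaces \cite{Milnor65}. Their stable tangent bundles are virtual sums of real
line bundles, so their rational Pontryagin classes vanish. This property passes to
products and connected sums, and Theorem~\ref{thm:A} applies.
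\end{proof}

Theorem~\ref{thm:B} assumes that the rank of the bundle is at least the dimension of
the base. We cannot remove this assumption, but for oriented bundles we can reduce its
removal to the Friedlander--Milnor conjecture \cite{Milnor83}.

\begin{proposition}\label{prop:FM}
Let $r\geq3$, and suppose that the map $B\SL_r(\bR)\to B\SO(r)$ from the classifying
space of the discrete group is an isomorphism on $\bF_p$-homology for all $p$. Then the
conclusion of Theorem~\ref{thm:B} holds for oriented bundles of rank $r$ over finite
connected complexes of any dimension.
\end{proposition}

\begin{proof}
Let $\xi$ be such a bundle over $X$, with vanishing rational Pontryagin classes. By
Theorem~\ref{thm:D}(i) and Lemma~\ref{lem:rational} it is enough to lift
$\xi_\bQ\colon X\to B\SO(r)_\bQ$ to $(\widetilde B_r)_\bQ$. The space $B\SO(r)_\bQ$ is a
product of Eilenberg--Mac\,Lane spaces, so $\xi_\bQ$ is determined by the rational
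Pontryagin and Euler classes of $\xi$. If $r$ is odd it is therefore null.

If $r$ is even then $e(\xi)^2=p_{r/2}(\xi)=0$ rationally. As $S^r_\bQ$ is the homotopy
fibre of the cup square $K(\bQ,r)\to K(\bQ,2r)$, the class $e(\xi)/2$ is realised by a map
$X\to S^r_\bQ$. Its composite with the rationalisation of $TS^r\colon S^r\to B\SO(r)$ is
$\xi_\bQ$, and $TS^r$ lifts to $\widetilde B_r$ by Theorem~\ref{thm:C}(i).
\end{proof}

\begin{example}
For $m\geq3$ apply Theorem~\ref{thm:A} to $\RP^{2m}$. The resulting manifold $M'$ is
tangentially flat and has $\chi(M')=1$. Its orientation cover is an integral homology
sphere, with a flat connection on its tangent bundle which is invariant under a free
involution. So the vanishing of the Euler characteristic of tangentially flat surfaces
does not survive in high dimensions even modulo $2$.
\end{example}

\begin{thebibliography}{GRW24}

\bibitem[BM58]{BottMilnor}
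R.~Bott and J.~Milnor, \emph{On the parallelizability of the spheres},
Bull. Amer. Math. Soc. \textbf{64} (1958), 87--89.

\bibitem[BG11]{BucherGelander}
M.~Bucher and T.~Gelander, \emph{The generalized Chern conjecture for manifolds that
are locally a product of surfaces}, Adv. Math. \textbf{228} (2011), 1503--1542.

\bibitem[CS74]{CappellShaneson}
S.~E. Cappell and J.~L. Shaneson, \emph{The codimension two placement problem and
homology equivalent manifolds}, Ann. of Math. (2) \textbf{99} (1974), 277--348.

\bibitem[GRW23]{GRW}
S.~Galatius and O.~Randal-Williams, \emph{The Alexander trick for homology spheres},
arXiv:2308.15607.

\bibitem[Hau76]{Hausmann}
J.-C. Hausmann, \emph{Homology sphere bordism and Quillen plus construction},
Algebraic $K$-theory (Evanston, 1976), Lecture Notes in Math. 551, Springer, 1976,
170--181.

\bibitem[HH79]{HausmannHusemoller}
J.-C. Hausmann and D.~Husemoller, \emph{Acyclic maps}, Enseign. Math. (2) \textbf{25}
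(1979), 53--75.

\bibitem[HV78]{HausmannVogel}
J.-C. Hausmann and P.~Vogel, \emph{The plus construction and lifting maps from high
dimensional manifolds}, Proc. Sympos. Pure Math. 32, Part 1, Amer. Math. Soc., 1978,
67--76.

\bibitem[HT75]{HirschThurston}
M.~W. Hirsch and W.~P. Thurston, \emph{Foliated bundles, invariant measures and flat
manifolds}, Ann. of Math. (2) \textbf{101} (1975), 369--390.

\bibitem[HT10]{HutchinsonTao}
K.~Hutchinson and L.~Tao, \emph{Homology stability for the special linear group of a
field and Milnor--Witt $K$-theory}, Doc. Math., Extra Volume Suslin (2010), 267--315.

\bibitem[Ker69]{Kervaire}
M.~A. Kervaire, \emph{Smooth homology spheres and their fundamental groups},
Trans. Amer. Math. Soc. \textbf{144} (1969), 67--72.

\bibitem[Kli17]{Klingler}
B.~Klingler, \emph{Chern's conjecture for special affine manifolds},
Ann. of Math. (2) \textbf{186} (2017), 69--95.

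\bibitem[Mil58]{Milnor58}
J.~Milnor, \emph{On the existence of a connection with curvature zero},
Comment. Math. Helv. \textbf{32} (1958), 215--223.

\bibitem[Mil65]{Milnor65}
J.~Milnor, \emph{On the Stiefel--Whitney numbers of complex manifolds and of spin
manifolds}, Topology \textbf{3} (1965), 223--230.

\bibitem[Mil83]{Milnor83}
J.~Milnor, \emph{On the homology of Lie groups made discrete},
Comment. Math. Helv. \textbf{58} (1983), 72--85.

\bibitem[Ran81]{Ranicki}
A.~Ranicki, \emph{Exact sequences in the algebraic theory of surgery},
Mathematical Notes 26, Princeton University Press, 1981.

\bibitem[Sch17]{Schlichting}
M.~Schlichting, \emph{Euler class groups and the homology of elementary and general
linear groups}, Adv. Math. \textbf{320} (2017), 1--81.

\bibitem[Smi77]{Smillie}
J.~Smillie, \emph{Flat manifolds with non-zero Euler characteristics},
Comment. Math. Helv. \textbf{52} (1977), 453--455.

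\bibitem[Sul75]{Sullivan}
D.~Sullivan, \emph{La classe d'Euler r\'eelle d'un fibr\'e vectoriel \`a groupe
structural $\SL_n(\bZ)$ est nulle}, C. R. Acad. Sci. Paris S\'er. A \textbf{281}
(1975), 17--18.

\bibitem[Sus84]{Suslin}
A.~A. Suslin, \emph{On the $K$-theory of local fields},
J. Pure Appl. Algebra \textbf{34} (1984), 301--318.

\end{thebibliography}
\end{document}
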